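\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sie}{\Lambda_{\mathrm{Siegel}}}

\begin{document}

\title[Roth's Theorem with Shifted Prime Differences]{On Roth's Theorem in the Primes with Shifted Prime Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a set of primes up to $N$, and write $\alpha=|A|/\pi(N)$. Naslund bounded $\alpha$ when $A$ has no three term progression, and the Kelley--Meka theorem now gives a quasi-polynomial bound under the same hypothesis. We assume only that $A$ avoids the progressions whose common difference is one less than a prime, and prove that
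\[
\alpha\ll\exp\left(-(\log N)^{c}\right)
\]
for an absolute constant $c>0$. The same bound holds for the density of a set of integers avoiding these progressions. Both results are best possible apart from the value of $c$.
\end{abstract}
\maketitle

\section{Introduction}

In 1953, Roth \cite{Roth} showed that a set $A\subset\{1,\dots,N\}$ without three distinct elements in arithmetic progression has size $O(N/\log\log N)$. After many improvements, Bloom and Sisask \cite{BSlog} brought the bound below $N/\log N$, and in 2023 Kelley and Meka \cite{KM} proved that
\[
|A|\ll N\exp\left(-c(\log N)^{1/12}\right).
\]
The exponent was raised to $1/9$ by Bloom and Sisask \cite{BSimp} and to $1/6-o(1)$ by Raghavan \cite{Rag}. By Behrend's construction \cite{Beh} it cannot exceed $1/2$.

For a set $A$ of primes up to $N$, the natural measure of size is the relative density $\alpha=|A|/\pi(N)$. Green \cite{Green} proved that $\alpha=o(1)$ when $A$ is progression free. His bound was strengthened by Helfgott and de Roton \cite{HR}, and then by Naslund \cite{Nas}, who obtained
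\begin{equation}\label{eq:naslund}
\alpha\ll\frac{(\log\log\log N)^{6}}{\log\log N}.
\end{equation}
The integer bounds have since become strong enough to apply to the primes directly, and Raghavan's theorem gives
\begin{equation}\label{eq:raghavan}
\alpha\ll\exp\left(-(\log N)^{1/6-o(1)}\right).
\end{equation}

All of these results require $A$ to avoid every progression. We will forbid only those whose difference is a shifted prime. For two term patterns this is the problem of S\'ark\"ozy \cite{Sar}, where a power saving is known \cite{GreenSar}. For three terms, Frantzikinakis, Host and Kra \cite{FHK} proved the qualitative theorem in the integers, and L\^e and Wolf \cite{LW} proved it in the primes. Quantitative versions in the integers were given by Tao and Ter\"av\"ainen \cite{TT} and by Krause, Mousavi, Tao and Ter\"av\"ainen \cite{KMTT}. These rest on the $W$ trick, in which the difference is made divisible by every prime up to some $w$. This forces $w\ll\log N$ and leaves an error of size $w^{-c}$, which is too large for sets as sparse as the primes. We know of no earlier bound of the strength of \eqref{eq:naslund} in this setting. We prove the following.

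\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $\sigma\in\{1,-1\}$, and let $A$ be a set of primes up to $N$ with relative density $\alpha$. If $A$ contains no progression $x,x+d,x+2d$ with $d+\sigma$ prime, then
\[
\alpha\ll\exp\left(-(\log N)^{c}\right).
\]
More precisely, if $N$ is large and $\alpha\geq\exp(-(\log N)^{c})$, then $A$ contains such a progression with $\log d\leq\left(\log(2\alpha^{-1}\log N)\right)^{C}$.
\end{thm}

This is deduced from a counting theorem for arbitrary sets of integers.

\begin{thm}\label{thm:count}
There is an absolute constant $c_{1}>0$ with the following property. Let $\sigma\in\{1,-1\}$, let $N$ be large, and let $\log\log N\leq L\leq(\log N)^{c_{1}}$. Every $A\subset\{1,\dots,N\}$ with $|A|\geq e^{-L}N$ contains at least $\exp(-L^{112})N^{2}$ progressions $x,x+d,x+2d$ with $d+\sigma$ prime.
\end{thm}

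The gain over \eqref{eq:raghavan} lies in the hypothesis. Our constant $c$ is small, and we do not improve the exponent for sets with no progressions at all.

The proof replaces the $W$ trick by a sieve. We pass to a generalized progression on which the density of $A$ is nearly maximal, and show that there the differences of the progressions in $A$ are equidistributed to every modulus up to $\exp(L^{3})$, with relative error $O(L^{-5})$. Brun's sieve can then remove the prime factors of $d+\sigma$ below $e^{40L}$. The remaining primes up to $\exp((\log N)^{1/10})$ are removed by the Cauchy--Schwarz inequality along the longest side of the generalized progression. Finally, a theorem of Leng \cite{Leng} takes us from sifted numbers to primes.

The equidistribution is proved with the sifting and positivity arguments of Kelley and Meka, in the form given by Bloom and Sisask \cite{BSexp}. We write these out because we need polynomial dependence on the error.

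\subsection{Preliminaries and Notation}

Implied constants are absolute, and $p$ always denotes a prime. We write $[N]=\{1,\dots,N\}$ and $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The average over a finite set $X$ is written $\E_{x\in X}$. For finitely supported $g$ on $\Z^{D}$ we put $\hat{g}(\theta)=\sum_{x}g(x)e(-\theta\cdot x)$, where $\theta\in(\R/\Z)^{D}$.

A \emph{box} is a set $\{m\in\Z^{D}:|m_{i}|\leq M_{i}\text{ for all }i\}$. A \emph{generalized progression} of dimension $D$ in an abelian group is the image of a box under a homomorphism which is injective on that box.

For a real function $\psi$ on $X^{3}$, where $X$ is finite, the box norm is defined by
\[
\|\psi\|_{\square}^{8}=\E_{s^{0},s^{1}\in X^{3}}\prod_{\omega\in\{0,1\}^{3}}\psi\left(s_{1}^{\omega_{1}},s_{2}^{\omega_{2}},s_{3}^{\omega_{3}}\right).
\]
If $b_{i}(s)$ does not depend on $s_{i}$, three applications of Cauchy--Schwarz give
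\begin{equation}\label{eq:box}
\left|\E_{s\in X^{3}}\psi(s)b_{1}(s)b_{2}(s)b_{3}(s)\right|\leq\|\psi\|_{\square}\|b_{1}\|_{\infty}\|b_{2}\|_{\infty}\|b_{3}\|_{\infty}.
\end{equation}
If $\psi:[N]\to\R$ is extended by zero to $\Z/10N\Z$, then its Gowers norm $\|\psi\|_{U^{3}[N]}$ is, up to a bounded factor, the box norm of $\psi(s_{1}+s_{2}+s_{3})$ on that group.

Given $A\subset[N]$ and $\sigma$, we define the counting operator
\[
T(\psi)=\frac{1}{N^{2}}\sum_{x}\sum_{d\geq3}1_{A}(x-d)1_{A}(x)1_{A}(x+d)\psi(d+\sigma).
\]
Under the substitution $d=s_{1}+s_{2}+s_{3}$, $x=z+s_{1}-s_{3}$, the terms $x-d$, $x$, $x+d$ are independent of $s_{1}$, $s_{2}$, $s_{3}$ respectively. Restoring the terms with $d\leq2$ and applying \eqref{eq:box} in $\Z/10N\Z$, we get
\begin{equation}\label{eq:vonneumann}
|T(\psi)|\ll\|\psi\|_{U^{3}[N]}+\|\psi\|_{\infty}/N.
\end{equation}

\section{Sieving the Differences}\label{sec:sieve}

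Throughout this section $N$ is large, $\log\log N\leq L\leq(\log N)^{1/200}$, and $A\subset[N]$ has $|A|\geq e^{-L}N$. In particular $L$ is large. Let $Q=\exp((\log N)^{1/10})$ and
\[
\Lambda_{Q}(n)=\prod_{p<Q}\frac{p}{p-1}1_{p\nmid n}.
\]
Our aim is to count progressions with this weight on the difference.

\begin{prop}\label{prop:sifted}
We have $T(\Lambda_{Q})\geq\exp(-L^{109})$.
\end{prop}

We fix the parameters
\[
\epsilon=L^{-5},\qquad\eta=\epsilon/10,\qquad\rho=\exp(-L^{3}),\qquad R=\lceil L^{43}\rceil,
\]
and call a quantity \emph{negligible} if it is $O(\exp(-L^{3}/2))$.

We begin by choosing where to count. For a generalized progression $P\subset\Z$ let $\delta(P)=\max_{x}|A\cap(x+P)|/|P|$. Let $\delta_{j}$ be the largest value of $\delta(P)$ over all $P$ of dimension at most $1+jR$ and size at least $N\exp(-jL^{100})$. Taking $P=\{-N,\dots,N\}$ shows that $\delta_{0}\geq e^{-L}/3$. Only sizes $|P|\leq3e^{L}N$ are therefore relevant, and so the maxima exist. Since $\delta_{j}\leq1$, there is a $j\ll L^{6}$ with $\delta_{j+1}\leq(1+\eta)\delta_{j}$.

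Take a generalized progression attaining $\delta_{j}$, and delete the coordinates with $M_{i}<\rho^{-20}$. Write the result as $P=\phi(\Omega)$, where $\Omega\subset\Z^{D}$ is a box with sides $M_{1}\geq\dots\geq M_{D}\geq\rho^{-20}$. The original progression is a disjoint union of translates of $P$, so $\delta:=\delta(P)\geq\delta_{j}$. As $1+jR\leq L^{50}$, the deletion loses a factor of at most $\exp(L^{54})$ in size. Thus
\begin{equation}\label{eq:size}
D\leq L^{50},\qquad|\Omega|\geq N\exp(-L^{108})\geq N^{1/2},\qquad\log M_{1}\gg(\log N)^{3/4}.
\end{equation}
Choose $x_{0}$ so that $A$ has density $\delta$ on $x_{0}+P$, and define
\[
f(m)=\delta^{-1}1_{A}(x_{0}+\phi(m))\qquad(m\in\Z^{D}).
\]
Then $0\leq f\leq3e^{L}$ and $\E_{m\in\Omega}f(m)=1$.

Call a generalized progression $P'\subset\Omega$ \emph{admissible} if its dimension is at most $D+R$ and $|P'|\geq\exp(-L^{99})|\Omega|$. Call $g:\Z^{D}\to\{0,\delta^{-1}\}$ \emph{spread} if
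\[
\E_{t\in P'}g(m+t)\leq1+\eta
\]
for all admissible $P'$ and all $m\in\Z^{D}$. If $P'$ is admissible and $q\geq1$ is an integer, then $q\cdot\phi(P')$ is among the progressions which define $\delta_{j+1}$. Hence
\begin{equation}\label{eq:spread}
t\mapsto f(m+qt)\text{ is spread for all }m\in\Z^{D}\text{ and }q\geq1.
\end{equation}

For $0\leq j\leq5$ let $\Omega_{j}=\{m\in\Z^{D}:|m_{i}|\leq\rho^{2j}M_{i}\}$. These boxes have size at least $\exp(-L^{54})|\Omega|$, so they are admissible, and $|\Omega_{j}+\Omega_{j+1}|\leq2|\Omega_{j}|$. If $|t_{i}|\leq10\rho^{2j+1}M_{i}$ for all $i$, then $\Omega_{j}$ and $\Omega_{j}+t$ differ in $O(D\rho|\Omega_{j}|)$ points. Such a shift has a negligible effect on the average over $\Omega_{j}$ of any function bounded by $e^{10L}$. We use this repeatedly below.

\subsection{The difference in residue classes}

The progressions with difference $\phi(u)$ are counted by
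\[
r(u)=\E_{z\in\Omega_{0}}f(z-u)f(z)f(z+u).
\]

\begin{prop}\label{prop:equi}
Let $1\leq q\leq\rho^{-1}$, and let $E\subset\Z^{D}$ be a union of $\gamma q^{D}$ cosets of $q\Z^{D}$. Then, up to a negligible error,
\[
\E_{u\in\Omega_{1}}r(u)1_{E}(u)=(1+O(\epsilon))\gamma.
\]
\end{prop}

We will use the almost-periodicity theorem of Croot and Sisask \cite{CS}; see also \cite{CLS,San}.

\begin{thm}[Croot--Sisask]\label{thm:CS}
Let $U,B$ be nonempty finite subsets of an abelian group with $|U+B|\leq K|U|$. Let $g$ be finitely supported, and put $g_{U}(t)=\E_{u\in U}g(t+u)$. For any $n\geq2$ and $0<\kappa<1$ there is $X\subset B$ with $|X|\geq(2K)^{-O(n/\kappa^{2})}|B|$ such that
\[
\|g_{U}(\cdot+t)-g_{U}\|_{\ell^{n}}\leq\kappa\|g\|_{\ell^{n}}\qquad\text{for all }t\in X-X.
\]
\end{thm}

The next lemma turns these almost periods into a generalized progression. The argument follows Sanders \cite{San}, Chang \cite{Chang} and Ruzsa \cite{Ruzsa}.

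\begin{lem}\label{lem:periods}
Let $K=\exp(L^{8})$ and $s\in\Z^{D}$. Suppose that $A_{1}\subset\Omega_{3}+s$ and $A_{2}\subset\Omega_{4}$ have relative densities at least $2/K$, and that $S\subset\Omega_{3}+\Omega_{4}+s$. Put
\[
h(t)=\E_{y\in A_{1},\,y'\in A_{2}}1_{S}(y-y'+t).
\]
Then there is an admissible $P'$ such that $|h(t)-h(0)|\leq\epsilon/50$ for all $t\in P'$.
\end{lem}

\begin{proof}
Let $\kappa=\epsilon/200$ and $\ell=\lceil\log(2K/\kappa)\rceil$. We have $|\Omega_{5}-A_{2}|\leq K|A_{2}|$ and $|S|\leq K|A_{1}|$. Apply Theorem \ref{thm:CS} with $U=-A_{2}$, $B=\Omega_{5}$, $g=1_{S}$, $n=\log K$ and accuracy $\kappa/(3\ell)$. This gives $X\subset\Omega_{5}$ with
\[
\log(|\Omega_{5}|/|X|)\ll\ell^{2}\kappa^{-2}\log^{2}K\ll L^{42}.
\]
By H\"older's inequality, a shift by an element of $X-X$ changes $h$ by at most $(|S|/|A_{1}|)^{1/n}\kappa/(3\ell)\leq\kappa/\ell$ at every point. Let $\mu$ be the uniform probability measure on $X$, and define $h'$ by $\hat{h}'=\hat{h}|\hat{\mu}|^{2\ell}$. Then $\|h-h'\|_{\infty}\leq\kappa$.

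Let $\Gamma=\{\theta:|\hat{\mu}(\theta)|\geq1/2\}$. Cauchy--Schwarz and Parseval give $\int|\hat{h}|\leq(|S|/|A_{1}|)^{1/2}\leq K$. Therefore, if $t$ satisfies
\begin{equation}\label{eq:annihilate}
|e(\theta\cdot t)-1|\leq\kappa/K\qquad\text{for all }\theta\in\Gamma,
\end{equation}
then $|h'(t)-h'(0)|\leq\kappa+2K4^{-\ell}\leq2\kappa$, and so $|h(t)-h(0)|\leq4\kappa=\epsilon/50$. It remains to find an admissible set of such $t$.

Put $m_{i}=\lfloor\rho^{10}M_{i}\rfloor$, and call $\theta$ \emph{small} if $\|\theta_{i}\|\leq3^{R}/m_{i}$ for all $i$. If $\theta$ is not small, summing a geometric series gives $|\E_{x\in\Omega_{5}}e(\theta\cdot x)|\leq3^{-R}$. Choose $\theta^{(1)},\dots,\theta^{(b)}\in\Gamma$, with $b\leq R$ maximal, so that no nontrivial combination of them with coefficients in $\{0,\pm1\}$ is small. Choose $|\zeta_{j}|=1$ with $\E_{x\in X}\zeta_{j}e(\theta^{(j)}\cdot x)\geq1/2$, and consider the positive function
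\[
\prod_{j=1}^{b}\left(1+\tfrac{1}{4}\operatorname{Re}\zeta_{j}e(\theta^{(j)}\cdot x)\right).
\]
Expanding the product shows that its mean on $\Omega_{5}$ is at most $2$. By Jensen's inequality and the bound $\log(1+v)\geq v-v^{2}$ for $|v|\leq1/4$, its mean on $X$ is at least $e^{b/16}$. Hence $b\ll L^{42}$, so $b<R$. By maximality, every $\theta\in\Gamma$ is the sum of a small frequency and a $\{0,\pm1\}$ combination of the $\theta^{(j)}$. With $\xi=\kappa/(7K(D+R))$, it follows that \eqref{eq:annihilate} holds whenever
\begin{equation}\label{eq:bohr}
|t_{i}|\leq\xi3^{-R}m_{i}\quad(i\leq D),\qquad\|\theta^{(j)}\cdot t\|\leq\xi\quad(j\leq b).
\end{equation}

Let $D'=D+b$. The points $(t,v)\in\Z^{D}\times\R^{b}$ with $v_{j}\equiv\theta^{(j)}\cdot t\pmod 1$ form a lattice of covolume $1$. Let $V\subset\R^{D'}$ be the body defined by $|t_{i}|\leq\xi3^{-R}m_{i}$ and $|v_{j}|\leq\xi$. By Minkowski's second theorem there are independent lattice vectors $w_{i}\in\lambda_{i}V$ with $\lambda_{1}\cdots\lambda_{D'}\leq2^{D'}/\operatorname{vol}V$. The integer combinations $\sum n_{i}w_{i}$ with $|n_{i}|\leq1/(D'\lambda_{i})$ are distinct lattice points of $V$, and their number is at least
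\[
(2D')^{-D'}\operatorname{vol}V\geq\exp(-O(L^{93}))|\Omega|.
\]
Since $\xi<1/2$, their projections to $\Z^{D}$ are distinct. These projections form an admissible generalized progression satisfying \eqref{eq:bohr}.
\end{proof}

Let $\nu$ be the distribution of a sum of four independent uniform points, two from $\Omega_{3}$ and two from $\Omega_{4}$. The boxes are symmetric, so $\hat{\nu}\geq0$. Set $k_{0}=2\lceil L\rceil$ and $k=k_{0}\lceil1/\epsilon\rceil$.

\begin{lem}\label{lem:sifting}
If $g$ is spread and $\Phi_{g}(t)=\E_{a\in\Omega_{2}}g(a)g(a+t)$, then $\|\Phi_{g}\|_{L^{k}(\nu)}\leq1+\epsilon$.
\end{lem}

\begin{proof}
Suppose not. Fixing two of the four summands in $\nu$, we find $s$ such that the mean of $\Phi_{g}(y-y')^{k}$ over $(y,y')\in(\Omega_{3}+s)\times\Omega_{4}$ exceeds $(1+\epsilon)^{k}$. Let
\[
S=\{t\in\Omega_{3}+\Omega_{4}+s:\Phi_{g}(t)\geq1+\epsilon/2\}.
\]
Choose $a_{1},\dots,a_{k}\in\Omega_{2}$ independently and uniformly. Let $A_{1}\subset\Omega_{3}+s$ and $A_{2}\subset\Omega_{4}$ consist of the points $y$ with $g(a_{j}+y)\neq0$ for all $j$. A pair $(y,y')$ lies in $A_{1}\times A_{2}$ with probability
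\[
\delta^{2k}\left(\E_{a\in\Omega_{2}}g(a+y)g(a+y')\right)^{k},
\]
and the inner average differs negligibly from $\Phi_{g}(y-y')$.

Let $Y$ be the proportion of pairs lying in $A_{1}\times A_{2}$, and let $Y'$ be the proportion which lie there and have $y-y'\notin S$. Since $\epsilon k\geq L$,
\[
\E Y\geq\delta^{2k}(1+0.9\epsilon)^{k},\qquad\E Y'\leq\delta^{2k}(1+0.6\epsilon)^{k}\leq\frac{\epsilon}{100}\E Y.
\]
Some choice of the $a_{j}$ therefore has $Y-50Y'/\epsilon\geq\delta^{2k}/2$, and this is at least $\exp(-O(L^{7}))$. For this choice Lemma \ref{lem:periods} applies, and $h(0)\geq1-\epsilon/50$. With $P'$ as in that lemma,
\[
\E_{y\in A_{1},\,y'\in A_{2}}\E_{t\in P'}\Phi_{g}(y-y'+t)\geq(1+\epsilon/2)(1-\epsilon/25)>(1+\eta)^{2}.
\]
But $P'$ and $\Omega_{2}$ are admissible and $g$ is spread, so $\E_{t\in P'}\Phi_{g}(m+t)\leq(1+\eta)^{2}$ for every $m$. This is a contradiction.
\end{proof}

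\begin{lem}\label{lem:mixing}
Let $g_{1},g_{2}$ be spread, with means $m_{1},m_{2}$ on $\Omega_{2}$, and let $F(t)=\E_{a\in\Omega_{2}}g_{1}(a)g_{2}(t-a)$. Then
\[
\|F-1\|_{L^{k_{0}}(\nu)}\ll\epsilon+|m_{1}-1|+|m_{2}-1|.
\]
\end{lem}

\begin{proof}
Put $G_{i}=(g_{i}-1)1_{\Omega_{2}}$ and
\[
\Psi_{i}(t)=\frac{1}{|\Omega_{2}|}\sum_{a}G_{i}(a)G_{i}(a+t),\qquad\Psi(t)=\frac{1}{|\Omega_{2}|}\sum_{a}G_{1}(a)G_{2}(t-a).
\]
On the support of $\nu$ we have, up to negligible errors,
\begin{equation}\label{eq:balanced}
1+\Psi_{i}=\Phi_{g_{i}}-2(m_{i}-1),\qquad F-1=\Psi+(m_{1}-1)+(m_{2}-1).
\end{equation}
By Lemma \ref{lem:sifting}, $\|1+\Psi_{i}\|_{L^{k}(\nu)}\leq1+\tau_{i}$, where $\tau_{i}=2\epsilon+2|m_{i}-1|\leq3$. Both $\hat{\Psi}_{i}$ and $\hat{\nu}$ are nonnegative, so every moment $\int\Psi_{i}^{j}\,d\nu$ is nonnegative. With $k'=k_{0}\lceil1/\tau_{i}\rceil\leq k$, the binomial theorem gives
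\[
\binom{k'}{k_{0}}\int\Psi_{i}^{k_{0}}\,d\nu\leq\int(1+\Psi_{i})^{k'}\,d\nu\leq(1+\tau_{i})^{k'}.
\]
As $k_{0}$ is even and $\binom{k'}{k_{0}}\geq(k'/k_{0})^{k_{0}}$, we get $\|\Psi_{i}\|_{L^{k_{0}}(\nu)}\ll\tau_{i}$. Finally,
\[
\int\Psi^{k_{0}}\,d\nu=\int\hat{\nu}(\theta_{1}+\dots+\theta_{k_{0}})\prod_{j=1}^{k_{0}}\frac{\hat{G}_{1}(\theta_{j})\hat{G}_{2}(\theta_{j})}{|\Omega_{2}|}\,d\theta_{j}.
\]
Since $\hat{\nu}\geq0$, Cauchy--Schwarz bounds this by $(\int\Psi_{1}^{k_{0}}d\nu)^{1/2}(\int\Psi_{2}^{k_{0}}d\nu)^{1/2}$. The lemma now follows from \eqref{eq:balanced}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equi}]
Let $t$ have distribution $\nu$, and let $a$ be an independent uniform point of $\Omega_{2}$. Shifting $u$ by $q(t-2a)$ preserves $E$ and changes the average over $\Omega_{1}$ negligibly. The density of $E$ in $\Omega_{1}$ differs negligibly from $\gamma$, because the sides of $\Omega_{1}$ are at least $\rho^{-18}$. It is therefore enough to prove that, for every $u\in\Omega_{1}$,
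\begin{equation}\label{eq:local}
\E_{t,a}\,r(u+q(t-2a))=1+O(\epsilon).
\end{equation}

Replace $z$ by $z+qt$ in the definition of $r$. Up to a negligible error, the left side of \eqref{eq:local} becomes $\E_{z}\E_{t}f(z+qt)F_{z}(t)$, where
\[
F_{z}(t)=\E_{a}f(z-u+2qa)f(z+u+2q(t-a)).
\]
Let $m(z)=\E_{a}f(z+2qa)$. By \eqref{eq:spread} and Lemma \ref{lem:mixing},
\[
\|F_{z}-1\|_{L^{k_{0}}(\nu)}\ll\epsilon+|m(z-u)-1|+|m(z+u)-1|.
\]
We have $m\leq1+\eta$ everywhere, while $\E_{z}m(z\pm u)$ differs negligibly from $1$. Thus $\E_{z}|m(z\pm u)-1|\ll\epsilon$.

The measure $\nu$ is an average of uniform measures on translates of $\Omega_{4}$, so $\E_{t}f(z+qt)\leq1+\eta$. H\"older's inequality then gives
\[
\E_{z}\E_{t}f(z+qt)|F_{z}(t)-1|\leq(1+\eta)(3e^{L})^{1/k_{0}}\,\E_{z}\|F_{z}-1\|_{L^{k_{0}}(\nu)}\ll\epsilon.
\]
Since $\E_{z}\E_{t}f(z+qt)$ differs negligibly from $1$, this proves \eqref{eq:local}.
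\end{proof}

\subsection{Removing the primes below $Q$}

We need only the simplest form of Brun's sieve.

\begin{lem}\label{lem:brun}
Let $\mu$ be a finite measure and $\mathcal{S}$ a set of primes below $y$. For $p\in\mathcal{S}$ let $E_{p}$ be an event and let $0\leq\gamma_{p}\leq1$. For squarefree $q$ put $E_{q}=\bigcap_{p\mid q}E_{p}$ and $\gamma_{q}=\prod_{p\mid q}\gamma_{p}$. Suppose that
\[
|\mu(E_{q})-\gamma_{q}|\leq\epsilon_{1}\gamma_{q}+\epsilon_{2}
\]
whenever $q$ is a product of at most $J$ distinct primes of $\mathcal{S}$, including $q=1$. Then, with $G=\sum_{p}\gamma_{p}$,
\[
\Big|\mu(\text{no }E_{p}\text{ occurs})-\prod_{p\in\mathcal{S}}(1-\gamma_{p})\Big|\leq\frac{2G^{J}}{J!}+\epsilon_{1}e^{G}+\epsilon_{2}y^{J}.
\]
\end{lem}

\begin{proof}
Truncate the inclusion--exclusion formula to the $q$ with fewer than $J$ prime factors. By the Bonferroni inequalities, the error is at most the sum of the terms with exactly $J$ prime factors. Apply this to $\mu$ and to independent events of probabilities $\gamma_{p}$, and subtract. The sum of $\gamma_{q}$ over the $q$ with $J$ prime factors is at most $G^{J}/J!$, its sum over all $q$ is at most $e^{G}$, and at most $y^{J}$ values of $q$ occur.
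\end{proof}

Let $e_{1}$ be the first basis vector of $\Z^{D}$, and put $d_{1}=\phi(e_{1})$. Then $d_{1}\neq0$ by injectivity. Also $|d_{1}|<N$, since otherwise each line in direction $e_{1}$ would meet the support of $f$ at most once, giving $\delta\leq1/M_{1}$. Set $y=e^{40L}$, so that $y<Q$, and let
\[
\mathcal{S}_{1}=\{p<Q:p<y\text{ or }p\mid d_{1}\},\qquad\mathcal{S}_{2}=\{p<Q\}\setminus\mathcal{S}_{1}.
\]
Factor $\Lambda_{Q}=w_{1}w_{2}$, where $w_{i}(n)=\prod_{p\in\mathcal{S}_{i}}\frac{p}{p-1}1_{p\nmid n}$, and put $\psi=\Lambda_{Q}-w_{1}$. Finally let $H=\lfloor\rho^{3}M_{1}\rfloor$. By \eqref{eq:size} we have $H\geq\exp((\log N)^{1/2})$. The following estimate is a variant of the comparison of Cram\'er models in \cite{TT}.

\begin{lem}\label{lem:uniform}
For every integer $b$ and $d=\pm d_{1}$, the function $\psi(b+(s_{1}+s_{2}+s_{3})d)$ on $[H]^{3}$ has box norm $O(e^{-4L})$.
\end{lem}

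\begin{proof}
If a prime below $Q$ divides both $b$ and $d$, the function vanishes, so we assume that there is no such prime. Write $n_{\omega}=b+(s_{1}^{\omega_{1}}+s_{2}^{\omega_{2}}+s_{3}^{\omega_{3}})d$. The eighth power of the box norm is $\sum_{I\subset\{0,1\}^{3}}(-1)^{|I|}Z_{I}$, where
\[
Z_{I}=\E_{s^{0},s^{1}\in[H]^{3}}\prod_{\omega}w_{1}(n_{\omega})\prod_{\omega\in I}w_{2}(n_{\omega}).
\]

Fix $I$. Let $E_{p}$ be the event that $p$ divides some $n_{\omega}$, where $\omega$ is restricted to $I$ if $p\in\mathcal{S}_{2}$, and let $\gamma_{p}$ be its density in $(\Z/p\Z)^{6}$. Then $\gamma_{p}\leq8/p$, so $G\leq8\log\log Q+O(1)\leq L$. The hypothesis of Lemma \ref{lem:brun} holds with $J=\lceil L^{2}\rceil$, $\epsilon_{1}=0$ and $\epsilon_{2}\ll Q^{J}/H$. Hence the probability that no $E_{p}$ occurs is $\prod_{p<Q}(1-\gamma_{p})+O(e^{-L^{2}})$. The factors $p/(p-1)$ in $Z_{I}$ have product $O(\log^{8}Q)=O(e^{L})$, and therefore
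\[
Z_{I}=Z\prod_{p\in\mathcal{S}_{2}}(1-\gamma_{p})\left(1-\frac{1}{p}\right)^{-|I|}+O(e^{L-L^{2}}),
\]
where $Z\ll e^{L}$ does not depend on $I$.

If $p\in\mathcal{S}_{2}$ then $p\nmid d$, so the linear parts of any two of the $n_{\omega}$ are independent modulo $p$. This gives $\gamma_{p}=|I|/p+O(p^{-2})$. As all such $p$ are at least $y$, the product above is $1+O(1/y)$. The terms $Z$ cancel in the alternating sum, which is thus $O(e^{-39L})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sifted}]
Put $n(u)=|\phi(u)|+\sigma$. Whatever the sign of $\phi(u)$, this is a factor of $\phi(u)^{2}-1$. Let $E_{p}=\{u:\phi(u)^{2}\equiv1\bmod p\}$, and let $\gamma_{p}$ be its density in $(\Z/p\Z)^{D}$. If $\phi$ vanishes identically modulo $p$, then $\gamma_{p}=0$. Otherwise $\gamma_{2}=1/2$, and $\gamma_{p}=2/p$ for odd $p$.

We first sieve by the primes below $y$, using the measure which gives $u\in\Omega_{1}$ the mass $r(u)/|\Omega_{1}|$. Take $J=\lceil L\rceil$, so that $y^{J}=\exp(O(L^{2}))$. By Proposition \ref{prop:equi}, Lemma \ref{lem:brun} applies with $\epsilon_{1}\ll L^{-5}$ and $\epsilon_{2}$ negligible. By Mertens' estimates, $e^{G}\ll L^{2}$ and $\prod_{p<y}(1-\gamma_{p})\gg L^{-2}$. The error in the lemma is $O(L^{-3})$, so the $u$ which avoid every $E_{p}$ with $p<y$ have mass $\gg L^{-2}$.

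Next we treat the primes $p\geq y$ dividing $d_{1}$, of which there are at most $\log N\leq e^{L}$. If $E_{p}$ is nonempty, then some coordinate of $u$ is confined to two classes modulo $p$ once the others are fixed. Thus $E_{p}$ has density $O(1/y)$ in $\Omega_{1}$. Since $r\ll e^{3L}$, these primes remove mass $O(e^{4L}/y)$ in total. We conclude that
\begin{equation}\label{eq:w1}
\E_{u\in\Omega_{1}}r(u)w_{1}(n(u))\gg L^{-2}.
\end{equation}

To replace $w_{1}$ by $\Lambda_{Q}$, we estimate
\[
\E_{z\in\Omega_{0},\,u\in\Omega_{1}}f(z-u)f(z)f(z+u)\psi(n(u)).
\]
Shift $u$ by $(s_{1}+s_{2}+s_{3})e_{1}$ and $z$ by $(s_{1}-s_{3})e_{1}$, and average over $s\in[H]^{3}$. The resulting error is negligible. The $u$ with $|\phi(u)|\leq3H|d_{1}|$ make up a proportion $O(\rho)$ of each line of $\Omega_{1}$ in direction $e_{1}$, so their contribution is also negligible. For every other $u$ the shift does not change the sign of $\phi(u)$, and so
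\[
n(u+(s_{1}+s_{2}+s_{3})e_{1})=n(u)\pm(s_{1}+s_{2}+s_{3})d_{1},
\]
with a sign that depends only on $u$. The three factors of $f$ are independent of $s_{1}$, $s_{2}$, $s_{3}$ respectively. By \eqref{eq:box} and Lemma \ref{lem:uniform}, the average over $s$ is $O(e^{3L}e^{-4L})$. Together with \eqref{eq:w1}, this gives
\[
\E_{z\in\Omega_{0},\,u\in\Omega_{1}}f(z-u)f(z)f(z+u)\Lambda_{Q}(n(u))\gg L^{-2}.
\]

The $u$ with $|\phi(u)|\leq2$ contribute negligibly here as well. The map which sends $(z,u)$ to $(x,d)=(x_{0}+\phi(z),|\phi(u)|)$ is at most two to one. Hence, by \eqref{eq:size},
\[
T(\Lambda_{Q})\gg L^{-2}\delta^{3}|\Omega_{0}||\Omega_{1}|N^{-2}\geq\exp(-3L^{108}).\qedhere
\]
\end{proof}

\section{Main Theorem}

It remains to replace $\Lambda_{Q}$ by the von Mangoldt function $\Lambda$. Following \cite{TT}, a \emph{Siegel zero} is a real zero $\beta>1-c_{*}/\log Q$ of the $L$-function of a primitive real character $\chi$ of conductor $q\leq Q$. Here $c_{*}$ is an absolute constant, small enough that there is at most one such zero. Define
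\[
\Sie(n)=\Lambda_{Q}(n)\left(1-\chi(n)n^{\beta-1}\right)
\]
if a Siegel zero exists, and $\Sie=\Lambda_{Q}$ otherwise. The first estimate below is due to Leng \cite{Leng}, and the second to Tao and Ter\"av\"ainen \cite{TT}.

\begin{thm}[Leng; Tao--Ter\"av\"ainen]\label{thm:primes}
There is an absolute constant $0<c_{0}<1$ such that
\[
\|\Lambda-\Sie\|_{U^{3}[N]}\ll\exp\left(-(\log N)^{c_{0}}\right),
\]
and, if a Siegel zero exists, $\|\Sie-\Lambda_{Q}\|_{U^{3}[N]}\ll q^{-c_{0}}$.
\end{thm}

\begin{prop}\label{prop:siegel}
Under the assumptions of Section \ref{sec:sieve}, we have $T(\Sie)\geq\exp(-L^{111})$.
\end{prop}

\begin{proof}
If there is no Siegel zero, this follows at once from Proposition \ref{prop:sifted}. If there is one and $q\geq\exp(L^{110})$, then \eqref{eq:vonneumann} and Theorem \ref{thm:primes} give
\[
T(\Sie)=T(\Lambda_{Q})+O\left(\exp(-c_{0}L^{110})+N^{-1/2}\right),
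\]
and Proposition \ref{prop:sifted} again suffices.

If $q<\exp(L^{110})$, we use the classical bound $1-\beta\gg q^{-1/2}(\log q)^{-2}$ from \cite[Chapter 14]{Dav}. For $n\geq2$ it gives
\[
1-\chi(n)n^{\beta-1}\geq1-2^{\beta-1}\gg1/q.
\]
Every term of $T(\Lambda_{Q})$ is nonnegative and has $d+\sigma\geq2$. Hence $T(\Sie)\gg T(\Lambda_{Q})/q\geq\exp(-2L^{110})$.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:count}]
Take $c_{1}=c_{0}/200$, so that $L^{112}=o((\log N)^{c_{0}})$. By Proposition \ref{prop:siegel}, Theorem \ref{thm:primes} and \eqref{eq:vonneumann},
\[
T(\Lambda)\geq\tfrac{1}{2}\exp(-L^{111}).
\]
The terms in which $d+\sigma$ is a proper prime power contribute $O(N^{-1/3})$. Every other nonzero term has weight at most $\log N\leq e^{L}$. There are therefore at least $\exp(-L^{112})N^{2}$ progressions in $A$ with $d+\sigma$ prime.
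\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from the second. Let $c=c_{1}/2$ and $C=1/c_{1}$, and suppose that $N$ is large and $\alpha\geq\exp(-(\log N)^{c})$. Put
\[
L=\log(2\alpha^{-1}\log N),\qquad N_{1}=\left\lceil\exp(L^{C})\right\rceil.
\]
Then $N_{1}$ is large, $N_{1}\leq N$, and $\log\log N_{1}\leq L\leq(\log N_{1})^{c_{1}}$. Cover $[N]$ by at most $2N/N_{1}$ intervals of $N_{1}$ integers. Since $|A|\geq\alpha N/\log N$, one of these contains at least $e^{-L}N_{1}$ elements of $A$. Translating this interval to $[N_{1}]$ and applying Theorem \ref{thm:count}, we find a progression in $A$ with $d+\sigma$ prime and $d\leq N_{1}/2\leq\exp(L^{C})$.
\end{proof}

\begin{rem}
Theorem \ref{thm:main} fails for $c>1/2$. Indeed, if $B\subset[N]$ is Behrend's set, then by averaging some translate of $B$ contains at least $|B|\pi(N)/(2N)$ of the primes up to $N$. These form a progression free set with $\alpha\geq\exp(-O(\sqrt{\log N}))$.

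The shifts $\sigma=\pm1$ are also the only possible ones. For any other integer $\sigma$, the primes congruent to $1$ modulo $4\max(|\sigma|,1)$ have positive relative density, and $d+\sigma$ is composite for each of their positive differences $d$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Beh} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. 32 (1946), 331--332.

\bibitem{BSlog} T. F. Bloom and O. Sisask, \emph{Breaking the logarithmic barrier in Roth's theorem on arithmetic progressions}, arXiv:2007.03528.

\bibitem{BSexp} T. F. Bloom and O. Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essential Number Theory 2 (2023), 15--44.

\bibitem{BSimp} T. F. Bloom and O. Sisask, \emph{An improvement to the Kelley--Meka bounds on three-term arithmetic progressions}, arXiv:2309.02353.

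\bibitem{Chang} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. 113 (2002), 399--419.

\bibitem{CLS} E. Croot, I. \L aba and O. Sisask, \emph{Arithmetic progressions in sumsets and $L^{p}$-almost-periodicity}, Combin. Probab. Comput. 22 (2013), 351--365.

\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010), 1367--1396.

\bibitem{Dav} H. Davenport, \emph{Multiplicative Number Theory}, third edition, Springer, 2000.

\bibitem{FHK} N. Frantzikinakis, B. Host and B. Kra, \emph{Multiple recurrence and convergence for sequences related to the prime numbers}, J. Reine Angew. Math. 611 (2007), 131--144.

\bibitem{Green} B. Green, \emph{Roth's theorem in the primes}, Ann. of Math. 161 (2005), 1609--1636.

\bibitem{GreenSar} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc. 37 (2024), 1121--1201.

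\bibitem{HR} H. A. Helfgott and A. de Roton, \emph{Improving Roth's theorem in the primes}, Int. Math. Res. Not. (2011), 767--783.

\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE FOCS (2023), 933--973.

\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for sets lacking polynomial progressions with shifted prime difference}, arXiv:2608.19525.

\bibitem{LW} T. H. L\^e and J. Wolf, \emph{Polynomial configurations in the primes}, Int. Math. Res. Not. (2014), 6448--6473.

\bibitem{Leng} J. Leng, \emph{Improved quadratic Gowers uniformity for the M\"obius function}, arXiv:2212.09635.

\bibitem{Nas} E. Naslund, \emph{On improving Roth's theorem in the primes}, Mathematika 61 (2015), 49--62.

\bibitem{Rag} R. Raghavan, \emph{Improved bounds for 3-progressions}, arXiv:2603.27045.

\bibitem{Roth} K. F. Roth, \emph{On certain sets of integers}, J. London Math. Soc. 28 (1953), 104--109.

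\bibitem{Ruzsa} I. Z. Ruzsa, \emph{Generalized arithmetical progressions and sumsets}, Acta Math. Hungar. 65 (1994), 379--388.

\bibitem{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012), 627--655.

\bibitem{Sar} A. S\'ark\"ozy, \emph{On difference sets of sequences of integers III}, Acta Math. Acad. Sci. Hungar. 31 (1978), 355--386.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, J. Eur. Math. Soc. 27 (2025); arXiv:2107.02158.

\end{thebibliography}

\end{document}
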